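\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Mb}{\ov{M}}
\newcommand{\Mgnb}{\ov{M}_{g,n}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\irr}{\operatorname{irr}}
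\newcommand{\col}{\colon}
\newcommand{\la}{\longrightarrow}
\newcommand{\ssm}{\smallsetminus}

\begin{document}

\title[Isomorphisms of compactified covers]{Isomorphisms between compactified covers of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Deligne--Mumford compactifications of arbitrary finite \'etale covers of $\cM_{g,n}$, in every genus, for $3g-3+n\geq 9$. We prove that the underlying projective variety determines the boundary, and deduce that every isomorphism between two of these varieties is induced by a mapping class. This gives the automorphism groups of the moduli spaces of stable spin curves, of Prym curves and of curves with level structure. For sufficiently deep covers we obtain the same conclusion for birational maps.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and preliminaries}

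\subsection{Introduction}

Many moduli spaces of curves with additional structure are finite \'etale covers of the stack $\cM_{g,n}$. Such a cover corresponds to a subgroup of finite index, $\Gamma$, of the pure mapping class group $\PMod_{g,n}$. Its coarse space is the quotient $M^\Gamma=\cT_{g,n}/\Gamma$ of Teichm\"uller space, and it has a natural compactification, $\Mb^\Gamma$, the normalization of $\Mgnb$ in the function field of $M^\Gamma$. The moduli spaces of stable spin curves and of Prym curves arise in this way; see \cite{Cor89}, \cite{Jar00}, \cite{BCF04}.

By the theorem of Royden and Earle--Kra, \cite{Roy71}, \cite{EK74}, apart from a few small types, all isomorphisms between the open varieties $M^\Gamma$ come from mapping classes; see also \cite{Moc98}. This paper is concerned with the same problem for the projective varieties $\Mb^\Gamma$. The point is to decide whether an isomorphism can move a boundary divisor into the interior. We show that it cannot, for every $\Gamma$, as soon as the dimension is at least $9$. The argument has three parts.

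\begin{enumerate}[(1)]
\item We prove that the boundary divisors which lie over a product of two positive-dimensional moduli spaces are mapped to boundary divisors.
\item On certain intersections of two such divisors we recover a forgetful map from the conormal bundles. Its singular fibers give the traces of the other boundary divisors.
\item We pass from these traces to the divisors themselves by degenerating test curves.
\end{enumerate}

For the trivial cover the problem is completely solved. Gibney, Keel and Morrison proved in \cite[Cor. 0.12]{GKM02} that the automorphisms of $\Mb_g$ preserve the boundary. The group $\Aut(\Mgnb)$ was computed by Bruno and Mella in \cite{BM13} for $g=0$, and by Massarenti in \cite{Mas14} in general. There are extensions to weighted pointed curves, \cite{MM17}, and to positive characteristic, \cite{FM17}. The idea of recognizing the forgetful maps is taken from these papers.

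Their proofs, however, rest on a classification of fibrations, obtained from Kapranov's model of $\Mb_{0,n}$ or from the Picard group of $\Mgnb$. For an arbitrary $\Gamma$ not even the Picard number of $\Mb^\Gamma$ is known. Moreover, covers can have new fibrations, such as the Prym maps in genus $4$ and $5$. As far as we know, the problem was open even for spin curves and Prym curves. Other rigidity properties of the open covers have been studied recently in \cite{AMP26} and \cite{Zho26}.

Some bound on the dimension is necessary, since $\Mb_{0,4}$, $\Mb_{1,1}$ and $\Mb_{1,2}$ have infinitely many automorphisms; see \cite{Mas14}. We do not claim that $9$ is optimal, and we do not treat the finitely many types with $3g-3+n\leq 8$.

\subsection{Outline of the paper}

We work over $\CC$. Throughout, $\Gamma\subset\PMod_{g,n}$ and $\Gamma'\subset \PMod_{g',n'}$ are subgroups of finite index, and
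\[
d:=3g-3+n\geq 9 .
\]
For $n=0$ this means $g\geq 4$.

In Section~\ref{sec:boundary} we describe the boundary strata of $\Mb^\Gamma$ and their conormal bundles. Sections~\ref{sec:split} and \ref{sec:tails} carry out parts (1) and (2) above. Part (3) opens Section~\ref{sec:iso} and yields our main result.

\begin{thmA}
Every isomorphism $\Mb^\Gamma\to\Mb^{\Gamma'}$ maps $M^\Gamma$ onto $M^{\Gamma'}$.
\end{thmA}

Let $\Mod_{g,n}$ be the mapping class group whose elements are allowed to permute the marked points.

\begin{thmB}
If $\Mb^\Gamma$ and $\Mb^{\Gamma'}$ are isomorphic, then $(g,n)=(g',n')$, and every isomorphism is induced by some $f\in\Mod_{g,n}$ with $f\Gamma f^{-1}=\Gamma'$. In particular
\[
\Aut(\Mb^\Gamma)\cong N_{\Mod_{g,n}}(\Gamma)/\Gamma .
\]
\end{thmB}

The classical examples are listed in Corollary~\ref{cor:examples}. The analogue of Theorem B for birational maps is false in general, as $M_{0,n}$ is rational. We end the paper by showing that it holds far enough up the tower of covers.

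\begin{thmC}
There is a subgroup of finite index $\Gamma_0\subset\PMod_{g,n}$ such that, for all $\Gamma,\Gamma'\subset\Gamma_0$, every birational map $M^\Gamma\dashrightarrow M^{\Gamma'}$ is induced by a mapping class.
\end{thmC}

\subsection{Graphs and stable curves}

Our general reference is \cite{ACG11}. Let $G$ be a stable graph of genus $g$ with $n$ legs. For a vertex $v$ we write $\Mb_v$ for the corresponding moduli space of stable pointed curves, and $d_v=\dim\Mb_v$. For an edge $e$ we write $\Psi_e$ for the sum, on $\prod_v\Mb_v$, of the cotangent classes at the two half-edges of $e$.

\begin{defi}
An edge $e$ is \emph{split} if, after contracting all the other edges, it joins two distinct vertices, both with $d_v\geq1$. A \emph{tail} is a vertex with $d_v=1$ which meets exactly one edge, this edge not being a loop. We use the same words for nodes and components of a stable curve.
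\end{defi}

So, a tail has either genus $1$ and no legs, or genus $0$ and three legs. A node which is not split is either non-separating, or \emph{of pair type}, by which we mean that it cuts off a rational component with exactly two marked points.

\begin{fact}\label{fact:psi}
The cotangent classes on $\Mb_{h,r}$ have the following properties.
\begin{enumerate}[(a)]
\item\label{psia} $\psi_i$ is nef, and $\psi_i^{3h-3+r}$ is positive and independent of $i$.
\item\label{psib} If $\pi$ forgets the $j$-th point, $j\neq i$, then $\psi_i=\pi^*\psi_i+\delta_{0,\{i,j\}}$.
\item\label{psic} $\psi_i\cdot C>0$ for every irreducible complete curve $C$ meeting $M_{h,r}$.
\end{enumerate}
\end{fact}

For $r=1$, part \eqref{psic} is due to Arakelov; see \cite{Ara71} and \cite[Ch. XIV]{ACG11}. The general case follows from \eqref{psib} by induction, since $\delta_{0,\{i,j\}}$ has positive degree on the fibers of $\pi$.

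\subsection{Teichm\"uller spaces}

In dimension at least $9$, the group $\Mod_{g,n}$ acts faithfully on $\cT_{g,n}$, and the smooth pointed curves with non-trivial automorphisms form a locus of codimension at least $2$; see \cite[Sect. XII.2]{ACG11}. We shall need two classical theorems.

\begin{fact}[\cite{Roy71}, \cite{EK74}, \cite{EM03}]\label{fact:royden}
In dimension at least $9$, a biholomorphism $\cT_{g,n}\to\cT_{g',n'}$ exists only if $(g,n)=(g',n')$, and it is then given by an element of $\Mod_{g,n}$.
\end{fact}

\begin{fact}[\cite{Ara71}, \cite{IS88}]\label{fact:rigid}
Two non-isotrivial holomorphic families of smooth pointed hyperbolic curves, over the same Riemann surface of finite type and with the same monodromy, are isomorphic.
\end{fact}

\section{The boundary of a compactified cover}\label{sec:boundary}

\subsection{Local charts}\label{subsec:charts}

Set $X=\Mb^\Gamma$ and let $p\col X\to\Mgnb$ be the natural finite map. We introduce two smooth proper Deligne--Mumford stacks with coarse space $X$.

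Fix $m\geq 1$ such that $\Gamma$ contains the $m$-th power of every Dehn twist. Let $\ov{\cM}^{[m]}_{g,n}$ be the stack of stable pointed curves with a balanced twisting of order $m$ at every node; see \cite{Ols07}, \cite{Chi08}. If the Kuranishi space of a stable curve $C$ has coordinates $(t_e,w)$, where $t_e$ smooths the node $e$, then a chart for this stack is the germ $\wt B$ with coordinates $(s_e,w)$, where
\[
t_e=s_e^m .
\]
By our choice of $m$, the cover $[\cT_{g,n}/\Gamma]\to\cM_{g,n}$ extends to a finite \'etale cover
\[
\wt\cX\la \ov{\cM}^{[m]}_{g,n}.
\]
Near a point $x\in X$ lying over $C$ we have $\wt\cX=[\wt B/G_x]$, where $G_x$ is a finite group, each of whose elements lifts the action of an automorphism of $C$. We can assume that $G_x$ acts linearly, permutes the $s_e$ up to scalars, and preserves the span of the coordinates $w$.

The second stack is the \emph{canonical stack} of $X$, written $\cX$. It depends only on the variety $X$, and there is a morphism $\wt\cX\to\cX$; see \cite[Prop. 2.8]{Vis89} and \cite[Sect. 4.1]{FMN10}. Its chart at $x$ is the quotient of $\wt B$ by the subgroup generated by the reflections in $G_x$.

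The mirror of a reflection cannot meet the locus of smooth curves. Hence it is a hyperplane $s_e=0$, and the reflection only rescales $s_e$. Therefore the chart of $\cX$ has coordinates $(z_e,w)$, with $z_e=s_e^{a_e}$ for some integers $a_e\geq1$. It follows that the reduced boundary
\[
\Delta=\cX\ssm[\cT_{g,n}/\Gamma]
\]
is a divisor with normal crossings, whose branches at $x$ correspond to the nodes of $C$. We set
\[
m_e=m/a_e .
\]
This positive rational number is the vanishing order of $t_e$ along $z_e=0$. It depends only on the irreducible component of $\Delta$ containing the branch.

\subsection{Strata}

Let $\Delta^{[k]}$ be the smooth proper stack parametrizing points of $\cX$ together with $k$ distinct, ordered, branches of $\Delta$. By a \emph{stratum} we mean a connected component, $Z$, of some $\Delta^{[k]}$.

A stratum has a stable graph with $k$ ordered edges. Its coarse space, also written $Z$, is a normal projective variety. It maps finitely onto the quotient of $\prod_v\Mb_v$ by the automorphisms of the graph which send each edge to itself. We write $\partial Z$ for the reduced divisor of the stack $Z$ where $\Delta$ has more than $k$ branches, and $Z^o=Z\ssm\partial Z$.

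Let $L_e$ be the conormal bundle, on $Z$, of the branch $e$. With rational coefficients we have
\begin{equation}\label{eq:conormal}
m_eL_e=\Psi_e,\qquad\qquad \Delta|_Z=\partial Z-\sum_e L_e .
\end{equation}
From the first identity and Fact~\ref{fact:psi} we get the following.

\begin{lemma}\label{lem:conormal}
Let $Z$ be a stratum and $e$ an edge of its graph.
\begin{enumerate}[(a)]
\item\label{cona} $L_e$ is nef, and its numerical dimension is the sum of $d_v$ over the vertices $v$ which meet $e$.
\item\label{conb} If $e$ is the only edge, then $L_e$ has positive degree on every irreducible complete curve meeting $Z^o$.
\end{enumerate}
\end{lemma}

\section{Split nodes}\label{sec:split}

From now on, until the proof of Theorem A is complete, we fix an isomorphism and use it to identify $X=\Mb^\Gamma=\Mb^{\Gamma'}$. The stack $\cX$ then carries two divisors with normal crossings, $\Delta$ and $\Delta'$. Objects defined by means of $\Gamma'$ will be marked by a prime. Every statement below holds also with $\Gamma$ and $\Gamma'$ interchanged.

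\subsection{Split divisors}

\begin{prop}\label{prop:split}
Every branch of $\Delta$ corresponding to a split node is a branch of $\Delta'$.
\end{prop}

\begin{proof}
Let $D$ be a stratum whose graph has one edge, which is split, and vertices $v_1,v_2$. We can assume $d_{v_1}\geq2$ and $d_{v_2}\geq 1$. Suppose, by contradiction, that the image of $D$ is not contained in $\Delta'$.

Let $\wt D$ be the corresponding stratum of $\wt\cX$, with the two sides of the node labelled, and let $\cP_i$ be the stack of $m$-twisted curves of type $v_i$. Normalizing at the node gives a proper morphism
\[
(q_1,q_2)\col\wt D\la\cP_1\times\cP_2 ,
\]
which is \'etale, as one sees in the charts.

Let $C$ be a smooth projective curve, and $c\col C\to\wt D$ a morphism such that $q_2\circ c$ is constant. Let $y(t)$ be a holomorphic arc in a chart of $\cP_2$, starting at this constant value and parametrized by a disc $U$. As $(q_1,q_2)$ is proper and \'etale, and $U$ is contractible, $c$ extends to a map
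\begin{equation}\label{eq:slide}
C\times U\la\wt D
\end{equation}
lifting $(q_1\circ c,\,y(t))$. We say that \eqref{eq:slide} \emph{slides} $C$ along the arc. Every complete curve in a fiber of $q_2$ can be slid, after passing to a finite cover. The same holds for the fibers of $q_1$.

\smallskip
\emph{Step 1.} The preimage of $\Delta'$ meets $\wt D^o$.

Suppose not. Take a curve $C$ in a fiber of $q_2$, meeting $\wt D^o$, and slide it along a non-constant arc of smooth curves. Let $C^o\subset C$ be the preimage of $\wt D^o$. Then $C^o\times U$ maps to $\wt D^o$, hence to $\cM_{g',n'}$, and the map to $M_{g',n'}$ is non-constant in each of the two variables. We have obtained a non-trivial deformation of a non-isotrivial family over the fixed curve $C^o$. This contradicts Fact~\ref{fact:rigid}.

\smallskip
So, the preimage of $\Delta'$ has an irreducible component, $P$, meeting $\wt D^o$; its dimension is $d-2$. Choose an irreducible component, $W$, of $P\times_{\cX}\Delta'^{[1]}$ dominating $P$. It maps to a stratum, $E$, of $\Delta'$ with one edge. We write $L_D$ and $L_E$ for the two conormal bundles on $W$.

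\smallskip
\emph{Step 2.} Through a general point of $W$ there is a complete curve $C$ with
\begin{equation}\label{eq:degrees}
L_E\cdot C=0\qquad\text{and}\qquad L_D\cdot C>0 .
\end{equation}

Near a general point $(x_1,x_2)$ of $P$, a chart of $\wt D$ is a product $B_1\times B_2$ of charts of $\cP_1$ and $\cP_2$, and the preimage of $\Delta'$ coincides with $P$.

If $P$ does not contain $\{x_1\}\times B_2$, we take $C$ in the fiber of $q_2|_P$, which has dimension at least $d_{v_1}-1\geq1$. We slide it along an arc such that $(x_1,y(t))$ is not contained in $P$. If $P$ contains $\{x_1\}\times B_2$, we take $C$ in the fiber of $q_1|_P$, which has dimension $d_{v_2}\geq 1$. As the point is general, $P$ is locally the product of a hypersurface of $B_1$ with $B_2$, so we can slide $C$ along an arc of $B_1$ which leaves this hypersurface. In both cases we replace $C$ by a finite cover mapping to $W$.

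The local equations of the branch $E$ now define an effective divisor on a neighborhood of $C\times\{0\}$ in $C\times U$. Since $C\times\{0\}$ has trivial normal bundle, this divisor has non-negative degree on it; that is, $L_E\cdot C\leq 0$. But $L_E$ is nef, so $L_E\cdot C=0$. Finally, $C$ meets $D^o$, hence $L_D\cdot C>0$ by Lemma~\ref{lem:conormal}\eqref{conb}.

\smallskip
\emph{Step 3.} Conclusion.

By \eqref{eq:degrees} and Lemma~\ref{lem:conormal}\eqref{conb}, the image of $W$ in $E$ is contained in $\partial' E$. It is a divisor, hence a component of $\partial' E$. After replacing $W$ by a finite cover, we have along $W$ a second branch, $E_1$, of $\Delta'$, and in each chart $W$ maps onto $E\cap E_1$. In particular the branch $D$ contains $E\cap E_1$. By assumption, it is different from $E_1$.

Let $z$ and $u$ be local equations of $D$ and $E$. Then $z|_{E_1}$ vanishes along $E\cap E_1$ to a finite order $k$, which is constant along $W$. The restrictions to $E\cap E_1$ of the functions $(z/u^k)|_{E_1}$ glue to a non-zero section of $L_D^{-1}\otimes L_E^{k}$ on $W$. Therefore this bundle has non-negative degree on every curve through a general point of $W$, contradicting \eqref{eq:degrees}.
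\end{proof}

\subsection{Chains}

\begin{defi}
Let $d_1,d_0,d_2$ be positive integers. A \emph{chain} of type $(d_1,d_0,d_2)$ is a stratum whose graph has three vertices $v_1,v_0,v_2$, with $d_{v_i}=d_i$, and two edges $e_1,e_2$, where $e_i$ joins $v_0$ to $v_i$.
\end{defi}

On a chain we abbreviate $L_i=L_{e_i}$ and $m_i=m_{e_i}$, and we write
\begin{equation}\label{eq:bc}
m_iL_i=b_i+c_i ,
\end{equation}
where $b_i$ is the cotangent class coming from $\Mb_{v_i}$ and $c_i$ is the one coming from $\Mb_{v_0}$.

\begin{prop}\label{prop:chain}
A chain $Z$ for $\Delta$ is a chain of the same type for $\Delta'$, and $m_1/m_2=m_1'/m_2'$.
\end{prop}

\begin{proof}
Both edges are split. By Proposition~\ref{prop:split}, $Z$ is also a connected component of $\Delta'^{[2]}$, with the same line bundles $L_1,L_2$. Their numerical dimensions are $\dim Z-d_2$ and $\dim Z-d_1$.

Let $G'$ be the graph of $Z$ as a stratum of $\Delta'$. By Lemma~\ref{lem:conormal}\eqref{cona}, each of the two edges of $G'$ misses some vertex. As $G'$ is connected, it is a path. The same lemma shows that its type is $(d_1,d_0,d_2)$.

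Next, expand by means of \eqref{eq:bc}:
\begin{align*}
(m_1L_1)^{d_1}(m_2L_2)^{d_0+d_2}&=\binom{d_0+d_2}{d_0}\,b_1^{d_1}c_2^{d_0}b_2^{d_2},\\
(m_1L_1)^{d_1+d_0}(m_2L_2)^{d_2}&=\binom{d_0+d_1}{d_0}\,b_1^{d_1}c_1^{d_0}b_2^{d_2}.
\end{align*}
The two monomials on the right are equal and positive, by Fact~\ref{fact:psi}\eqref{psia}. Dividing, we see that $(m_1/m_2)^{d_0}$ is determined by the type and by the intersection numbers of $L_1$ and $L_2$.
\end{proof}

\section{Strata with two tails}\label{sec:tails}

In this section $Z$ is a chain of type $(1,d-4,1)$, so that $v_1$ and $v_2$ are tails. By Proposition~\ref{prop:chain}, it is such a chain for both boundaries. We have morphisms of varieties
\[
q=(q_1,q_2)\col Z\la\Mb_{v_1}\times\Mb_{v_2},\qquad\qquad \rho\col Z\la\Mb_{v_0},
\]
and similarly $q'$ and $\rho'$. We denote by $x_1,x_2$ the marked points of the middle curve at which the tails are attached. Our aim is to compare $\partial Z$ and $\partial'Z$.

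\subsection{Slices}

A \emph{slice} is a connected component of a general fiber of $q$. It is a normal projective variety, which $\rho$ maps finitely onto $\Mb_{v_0}$.

\begin{lemma}\label{lem:slice}
The maps $q$ and $q'$ have the same slices.
\end{lemma}

\begin{proof}
Let $k=\dim Z$, and consider the form $\langle\alpha,\beta\rangle=\alpha\cdot\beta\cdot L_1^{k-2}$ on divisor classes. As $L_1$ is nef, the form has at most one positive eigenvalue, by the Hodge index theorem.

The classes $L_1$ and $c_2$ are pulled back from $\Mb_{v_1}\times\Mb_{v_0}$, which has dimension $k-1$. Hence they are isotropic and orthogonal to each other. The same is true of $L_1$ and $c_2'$. On the other hand $\langle L_1,b_2\rangle>0$, so $L_1$ is not in the radical. Therefore the form is negative semidefinite on $L_1^\perp$, and this forces $\langle c_2,c_2'\rangle=0$. By \eqref{eq:bc}, the class
\[
\frac{b_2}{m_2}-\frac{b_2'}{m_2'}=\frac{c_2'}{m_2'}-\frac{c_2}{m_2}
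\]
is thus isotropic. Since $b_2$ and $b_2'$ are pulled back from curves, we obtain $\langle b_2,b_2'\rangle=0$.

Let $\Phi$ be a component of a general fiber of $q_2$. We have shown that $b_2'\cdot L_1^{k-2}\cdot\Phi=0$. As $L_1$ is nef and big on $\Phi$, the nef class $b_2'$ is numerically trivial on $\Phi$; that is, $q_2'$ is constant on $\Phi$. The same argument applies to $q_1$, and with $q$ and $q'$ interchanged.
\end{proof}

\subsection{The forgetful map}

Fix a slice $Y$. Let $\varpi$ be the composition of $\rho|_Y$ with the map which forgets $x_2$, and define $\varpi'$ likewise. All fibers of these two maps have pure dimension one. We consider fibers with their reduced structure.

\begin{lemma}\label{lem:fibers}
At every point of $Y$, the fibers of $\varpi$ and of $\varpi'$ have the same germ.
\end{lemma}

\begin{proof}
Let $R=\rho^*\delta_{0,\{x_1,x_2\}}$, and define $R'$ likewise. We claim that
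\begin{equation}\label{eq:R}
R/m_1=R'/m_1' .
\end{equation}

Let $P$ be a component of $R$. At its general point $\Delta$ has a third branch, $e$, and the coefficient of $P$ in $R$ is $m_e$. The node $e$ separates the two tails from the rest of the curve, so it is split. By Proposition~\ref{prop:split}, $P$ is a component of $\partial'Z$, cut out by the same branch.

Since $P$ meets the general fiber of $q$, Lemma~\ref{lem:slice} shows that it lies over a boundary divisor of $\Mb_{v_0'}$. The classes $L_1$ and $L_2$ are numerically trivial on the intersection of $P$ with a slice. Hence $\psi_{x_1}$ and $\psi_{x_2}$ are numerically trivial on that boundary divisor. By Fact~\ref{fact:psi}\eqref{psia}, each $x_i$ then lies on a component without moduli. There is at most one such component, as $d-4>1$, so the divisor is $\delta_{0,\{x_1,x_2\}}$.

Thus $P$ occurs in $R'$, with coefficient $m_e'$. The branches $e_1$ and $e$ define a chain of type $(1,2,d-5)$, hence $m_e/m_1=m_e'/m_1'$ by Proposition~\ref{prop:chain}. By symmetry, \eqref{eq:R} is proved.

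On $Y$ we have $m_1L_1=c_1$. Therefore Fact~\ref{fact:psi}\eqref{psib} and \eqref{eq:R} give
\[
\frac{\varpi^*\psi_{x_1}}{m_1}=\Bigl(L_1-\frac{R}{m_1}\Bigr)\Big|_Y=\frac{\varpi'^*\psi_{x_1}}{m_1'} .
\]
So $\varpi'^*\psi_{x_1}$ has degree zero on each component of a general fiber of $\varpi$. Such a component is not contained in $\partial'Z$, hence it is contracted by $\varpi'$, by Fact~\ref{fact:psi}\eqref{psic}.

It follows that the image of $(\varpi,\varpi')$ has dimension $\dim Y-1$. Consequently, through every point of $Y$ there is a curve contracted by both maps. Applying this at a general point of any component of any fiber of $\varpi$, we see that the component is contracted by $\varpi'$. We conclude by symmetry.
\end{proof}

\begin{lemma}\label{lem:branches}
Let $y\in Y$.
\begin{enumerate}[(a)]
\item\label{bra} If $\varpi(y)$ parametrizes a smooth curve, then the germ at $y$ of the fiber of $\varpi$ is irreducible.
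\item\label{brb} Suppose $\rho(y)$ is a general point of a boundary divisor of $\Mb_{v_0}$ whose node is not split as a node of the whole curve. Then the fiber of $\varpi$ has an irreducible component through $y$ containing a point at which the germ of the fiber is reducible.
\end{enumerate}
\end{lemma}

\begin{proof}
By Subsection~\ref{subsec:charts}, $Y$ is locally a finite quotient of the cover $t_e=s_e^m$ of the Kuranishi space of the middle curve. The finite group acts by lifts of automorphisms of this pointed curve.

In case \eqref{bra}, the middle curve is smooth, or has one rational component carrying $x_2$ and one other marked point. On Kuranishi spaces the forgetful map is a projection $(t,w)\mapsto w$, where $t$ is the position of $x_2$ or the smoothing parameter of the node. The preimage of the fiber in the chart is a single disc, so its image is an irreducible germ.

In case \eqref{brb}, the point $\varpi(y)$ parametrizes a curve, $C_0$, with one node. No automorphism of $C_0$ exchanges the two branches of the node. This is clear for a node of pair type. For a non-separating node, the normalization of $C_0$, with the marked points of $C_0$ only, varies in a moduli space of dimension $d-8\geq1$. Its automorphism group is thus finite, and does not exchange two general points.

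A component of the fiber through $y$ maps onto a component of the fiber of the forgetful map. Hence it contains a point $y_0$ at which $x_2$ lies on a rational component inserted at the node of $C_0$. Let $a,b$ be the two nodes on this rational component. On Kuranishi spaces the forgetful map is $(t_a,t_b,w)\mapsto(t_at_b,w)$. So, in the chart at $y_0$, the preimage of the fiber is
\[
\{w=0,\ s_as_b=0\}.
\]
The finite group does not exchange $a$ and $b$. Therefore these two discs have distinct images in $Y$.
\end{proof}

\subsection{The traces of the two boundaries}

\begin{prop}\label{prop:trace}
There is a dense open subset of $\Mb_{v_1}\times\Mb_{v_2}$ over which $\partial Z$ and $\partial'Z$ coincide.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:slice} and by symmetry, it suffices to show that $Y\cap\partial'Z\subset\partial Z$ for a slice $Y$. Let $y$ be a general point of a component of $Y\cap\partial'Z$, and let $e$ be the third branch of $\Delta'$ at $y$. If $e$ is split for $\Gamma'$, then $y\in\partial Z$ by Proposition~\ref{prop:split}.

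Otherwise, apply Lemma~\ref{lem:branches}\eqref{brb} to $\varpi'$. It gives an irreducible curve through $y$, contracted by $\varpi'$, and a point $y_0$ on it where the fiber of $\varpi'$ has a reducible germ. By Lemma~\ref{lem:fibers} we have $\varpi(y_0)=\varpi(y)$, and the fiber of $\varpi$ has a reducible germ at $y_0$. By Lemma~\ref{lem:branches}\eqref{bra}, the curve parametrized by $\varpi(y)$ is singular. Hence $y\in\partial Z$.
\end{proof}

There are finitely many strata, so we can choose the same open set for all $Z$ whose tails are of given kinds. We say that two smooth tails form a \emph{general pair} if their moduli lie in this set.

\begin{cor}\label{cor:trace}
\begin{enumerate}[(a)]
\item\label{tra} If $p(x)$ has a general pair of tails, then $\Delta$ and $\Delta'$ have the same number of branches at $x$.
\item\label{trb} Let $C\subset X$ be an irreducible complete curve. Suppose that $p(C)$ is obtained by attaching a fixed general pair of tails to a varying stable curve. Then $\Delta\cdot C=\Delta'\cdot C$.
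\end{enumerate}
\end{cor}

\begin{proof}
The point $x$, and a finite cover of $C$, lift to a chain $Z$ over the open set of Proposition~\ref{prop:trace}. The branches of $\Delta$ other than $e_1,e_2$ correspond to the branches of $\partial Z$, and similarly for $\Delta'$; this gives \eqref{tra}. By \eqref{eq:conormal} we have $(\Delta-\Delta')|_Z=\partial Z-\partial'Z$, which gives \eqref{trb}.
\end{proof}

\section{Isomorphisms of compactified covers}\label{sec:iso}

\subsection{The boundary is preserved}

We shall use the lifts to $X$ of some standard test curves; see \cite{HM98}. Let $\xi\col\Mb_{h,r}\to\Mgnb$ be one of the following maps, each with a distinguished marked point $x$.

\begin{enumerate}[(i)]
\item\label{ti} $(h,r)=(g,n-1)$, and $\xi$ attaches at $x$ a rational curve with two marked points.
\item\label{tii} $(h,r)=(g-1,n+2)$, and $\xi$ glues $x$ to another marked point.
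\item\label{tiii} $(h,r)=(g,n)$, and $\xi$ is the identity.
\end{enumerate}

Let $V$ be the normalization of a component of $X\times_{\Mgnb}\Mb_{h,r}$ dominating $\Mb_{h,r}$. Forgetting $x$ gives a map $V\to\Mb_{h,r-1}$. A \emph{test curve} is an irreducible component of a general fiber of this map.

The test curves of type \eqref{ti} cover a dense subset of each component of $\Delta$ of pair type. Those of type \eqref{tii} cover a dense subset of each non-separating component, and those of type \eqref{tiii} cover a dense subset of $X$.

\begin{lemma}\label{lem:test}
For every test curve $F$ we have $\Delta\cdot F=\Delta'\cdot F$.
\end{lemma}

\begin{proof}
Let $n_0$ be the number of marked points of $\Mb_{h,r-1}$ which are among the original $n$ points. In the three cases, $3h+n_0$ equals $d+1$, $d$ and $d+2$, respectively. Hence $h+\lfloor n_0/3\rfloor\geq3$. So there is a curve $C_0\in\Mb_{h,r-1}$ consisting of a central component and three tails, where the tails carry only original marked points. We choose their moduli so that any two of them form a general pair.

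After Stein factorization, we can specialize $F$ to an effective cycle supported on the fiber of $V$ over $C_0$. Along each component of this fiber the point $x$ moves on a single component of $C_0$, so at least two of the tails are left untouched. The statement follows from Corollary~\ref{cor:trace}\eqref{trb}.
\end{proof}

\begin{thm}\label{thm:boundary}
$\Delta=\Delta'$.
\end{thm}

\begin{proof}
Write $\Delta-\Delta'=B-B'$, where $B$ and $B'$ are reduced effective divisors without common components. By Proposition~\ref{prop:split}, no component of $B$ is split. If a test curve $F$ is not contained in $B'$, then Lemma~\ref{lem:test} gives
\begin{equation}\label{eq:BF}
B\cdot F=B'\cdot F\geq0 .
\end{equation}
This applies to the test curves of type \eqref{tiii}, and to those which cover a component of $B$.

\smallskip
\emph{Step 1.} $B$ has no component of pair type.

Suppose $D$ is such a component, and let $F$ be a test curve of type \eqref{ti} in $D$. A further node appears along $F$ only when $x$ meets another marked point. That node cuts off three marked points, so it is split, and its branch is not in $B$. Hence $B\cdot F=-L_D\cdot F$. This is negative by Lemma~\ref{lem:conormal}\eqref{conb}, contradicting \eqref{eq:BF}.

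\smallskip
\emph{Step 2.} If $g\neq1$, then $B=0$.

By Step 1 all components of $B$ are non-separating, so we can assume $g\geq2$. Suppose $B\neq0$, and choose a component $D$ of $B$ for which the multiplicity $m_D$ is minimal. Then $p^*\delta_{\irr}-m_DB$ is effective and does not contain $D$. For a test curve $F$ of type \eqref{tii} in $D$ we get
\[
m_D\,B\cdot F\leq p^*\delta_{\irr}\cdot F .
\]
The right side is a positive multiple of the degree of $\delta_{\irr}$ on the corresponding test curve in $\Mgnb$, which is $2-2g<0$. This contradicts \eqref{eq:BF}.

\smallskip
\emph{Step 3.} If $g=1$, then $B'=0$.

Here $n\geq9$. By Step 1, the test curves of type \eqref{tiii} do not meet $B$. By \eqref{eq:BF} they do not meet $B'$ either. Suppose $E$ is a component of $B'$. Then $p(E)$ meets $M_{1,n}$, and misses the general fiber of each of the $n$ forgetful maps. Hence $p(E)\cap M_{1,n}$ is invariant under moving any one of the marked points, and so $p(E)$ is the fiber of the $j$-invariant over a finite value.

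This fiber contains a curve with exactly two nodes, consisting of a smooth curve of genus one and a general pair of rational tails. At a point of $E$ lying over it, $\Delta'$ has at least three branches: the two split branches of $\Delta$, and a branch of $E$. This contradicts Corollary~\ref{cor:trace}\eqref{tra}.

\smallskip
\emph{Step 4.} If one of $B$ and $B'$ is zero, then so is the other.

By symmetry we can assume $B'=0$, that is, $\Delta'\subset\Delta$. Suppose $D$ is a component of $B$. Then $p(D)$ is a boundary divisor which is not split, and by the proof of Lemma~\ref{lem:test} it contains a curve with a general pair of tails. At a point of $D$ lying over this curve, $\Delta'$ has fewer branches than $\Delta$. This again contradicts Corollary~\ref{cor:trace}\eqref{tra}.
\end{proof}

Theorem A is proved.

\subsection{Automorphism groups}

\begin{proof}[Proof of Theorem B]
By Theorem~\ref{thm:boundary}, an isomorphism $\Mb^\Gamma\to\Mb^{\Gamma'}$ induces an isomorphism of stacks $[\cT_{g,n}/\Gamma]\to[\cT_{g',n'}/\Gamma']$. This lifts to a biholomorphism of the universal covers, which conjugates $\Gamma$ to $\Gamma'$. By Fact~\ref{fact:royden}, the types agree and the lift is a mapping class $f$.

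Conversely, any $f\in\Mod_{g,n}$ with $f\Gamma f^{-1}=\Gamma'$ induces an isomorphism $M^\Gamma\to M^{\Gamma'}$ lying over a permutation of the marked points. It therefore extends to the normalizations of $\Mgnb$.

Finally, suppose $\Gamma=\Gamma'$ and $f$ induces the identity. Then $f$ agrees at every point of $\cT_{g,n}$ with some element of the countable group $\Gamma$. Hence it agrees everywhere with one of them, and $f\in\Gamma$.
\end{proof}

We write $\ov S^{\pm}_{g,n}$, $\ov R_{g,n}$ and $\Mgnb(\ell)$ for the compactified covers parametrizing pointed curves with, respectively, an even or odd theta characteristic, a line bundle of order two, and a symplectic basis of the first homology modulo $\ell$.

\begin{cor}\label{cor:examples}
Let $g\geq2$ and $3g-3+n\geq9$. Then
\[
\Aut(\ov S^{+}_{g,n})\cong\Aut(\ov S^{-}_{g,n})\cong\Aut(\ov R_{g,n})\cong\mathfrak S_n,
\]
\[
\Aut(\Mgnb(\ell))\cong\Sp_{2g}(\ZZ/\ell\ZZ)\times\mathfrak S_n .
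\]
In particular, for $g\geq4$ the varieties $\ov S_g^+$, $\ov S_g^-$ and $\ov R_g$ have no non-trivial automorphisms.
\end{cor}

\begin{proof}
The group $\Mod_{g,n}$ surjects onto $\Sp_{2g}(\ZZ/\ell\ZZ)\times\mathfrak S_n$, and the kernel defines $\Mgnb(\ell)$. In the other cases $\ell=2$, and $\Gamma$ is the preimage of $H\times\{1\}$, where $H$ is the stabilizer of a quadratic form or of a non-zero vector.

It suffices to check that $H$ is its own normalizer in $\Sp_{2g}(\ZZ/2\ZZ)$. The stabilizer of a non-zero vector fixes no other non-zero vector. For $g\geq2$ the stabilizer of a quadratic form fixes no non-zero linear form, hence no other quadratic form refining the symplectic form. In each case the normalizer must fix the given object.
\end{proof}

\subsection{An application}

We now turn to birational maps.

\begin{prop}\label{prop:norational}
There is a subgroup of finite index $\Gamma_0\subset\PMod_{g,n}$ such that $\Mb^\Gamma$ contains no rational curve, for every $\Gamma\subset\Gamma_0$.
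\end{prop}

\begin{proof}
We use the following weak form of the Arakelov inequality. There is a constant $c>0$, depending only on $d$, with this property: if $3h-3+r\leq d$, and $\PP^1\to\ov{\cM}_{h,r}$ is a non-isotrivial, generically smooth, family with $s$ singular fibers, then $s\geq3$ and the total boundary class satisfies
\begin{equation}\label{eq:arakelov}
\deg\delta\leq c\,(s-2).
\end{equation}
Indeed, the Weil--Petersson metric has holomorphic sectional curvature bounded above by a negative constant, and its K\"ahler form represents a positive multiple of the ample class $\kappa_1$; see \cite{Wol10}. So the Ahlfors--Schwarz lemma bounds $\deg\kappa_1$, and hence $\deg\delta$, by a multiple of $s-2$.

Fix an integer $N\geq c$. Abelian subgroups of $\Mod_{g,n}$ are separable, by \cite{LM07}, and there are finitely many topological types of pants decompositions. Hence there is a normal subgroup of finite index, $\Gamma_0\subset\PMod_{g,n}$, in which every multitwist has all its exponents divisible by $N$. We can also assume that $\Gamma_0$ acts trivially on the homology of the punctured surface modulo $3$. Then an element of $\Gamma_0$ which preserves a multicurve, and is periodic on its complement, is a multitwist; see \cite[Thm. 1.2]{Iva92}.

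Let $\Gamma\subset\Gamma_0$. By what we just said, the local groups $G_x$ act trivially on the Kuranishi spaces, so $\Mb^\Gamma$ carries a family of stable curves. Moreover every $t_e$ is locally the $N$-th power of a holomorphic function on $\Mb^\Gamma$.

Suppose we have a non-constant map $\PP^1\to\Mb^\Gamma$. Pull back the family and normalize it along the nodes of the general fiber. As $\PP^1$ is simply connected, we obtain a union of generically smooth families of stable pointed curves, one of which is not isotrivial. Each of its $s$ singular fibers contributes at least $N$ to $\deg\delta$. Thus $Ns\leq c(s-2)$ by \eqref{eq:arakelov}, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $\Gamma_0$ as in Proposition~\ref{prop:norational}, and let $\varphi\col\Mb^\Gamma\dashrightarrow\Mb^{\Gamma'}$ be birational. Choose a resolution of $\Mb^\Gamma$ on which $\varphi$ becomes a morphism. Since $\Mb^\Gamma$ has quotient singularities, it is Kawamata log terminal, and the fibers of the resolution are rationally chain connected by \cite{HMc07}. As $\Mb^{\Gamma'}$ contains no rational curve, these fibers are contracted, so $\varphi$ is a morphism. The same holds for $\varphi^{-1}$. Hence $\varphi$ is an isomorphism, and Theorem B applies.
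\end{proof}

\end{document}
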